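\documentclass[11pt]{amsart}
\usepackage{amssymb,stmaryrd,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\rad}{\mathsf{rad}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Ext}{\mathsf{Ext}}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\CM}{\mathsf{CM}}
\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\Ind}{\mathsf{Ind}}
\DeclareMathOperator{\Spec}{\mathsf{Spec}}
\DeclareMathOperator{\Up}{\mathsf{Up}}
\DeclareMathOperator{\rk}{\mathsf{rk}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
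\newcommand{\idm}{\mathfrak{m}}
\newcommand{\idp}{\mathfrak{p}}
\newcommand{\idq}{\mathfrak{q}}
\newcommand{\kA}{\mathcal{A}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kL}{\mathcal{L}}
\newcommand{\kM}{\mathcal{M}}
\newcommand{\kO}{\mathcal{O}}
\newcommand{\kT}{\mathcal{T}}
\newcommand{\kU}{\mathcal{U}}
\newcommand{\kV}{\mathcal{V}}
\newcommand{\kX}{\mathcal{X}}
\newcommand{\kY}{\mathcal{Y}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\lar}{\longrightarrow}
\newcommand{\head}[1]{\smallskip\noindent\underline{#1}.}

\title{Classification of tame two-dimensional orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Cohen--Macaulay representation type of every non-commutative order over $\CC\llbracket x,y\rrbracket$. Such an order is tame if it is nodal in codimension one and its log center is log canonical. In all other cases it is wild.
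\end{abstract}

\maketitle

\section{Introduction}

In Krull dimension one, tameness is a ring-theoretic property. By a theorem of Drozd \cite{DrozdNodal}, the finite length modules over an order over an algebraically closed field form a tame category if the order is nodal, and a wild one otherwise. In dimension two, one studies maximal Cohen--Macaulay modules instead. Two-dimensional orders with finitely many indecomposable ones were classified by Artin \cite{Artin} and by Reiten and Van den Bergh \cite{RVdB}. Chan, Hacking and Ingalls \cite{CHI} identified the normal ones among them with the log terminal orders. Burban and Drozd asked in \cite{BDsurvey} which two-dimensional orders are tame.

The published evidence is mostly commutative. Normal log canonical singularities are tame by work of Kahn \cite{Kahn} and of Drozd, Greuel and Kashuba \cite{DGK}, who expected all other normal singularities to be wild. This was confirmed for Gorenstein singularities in \cite{FR}; for rational ones, see the result of Drozd and Greuel reported in \cite{BDsurvey}. Degenerate cusps are tame by \cite{BDmemoir}. On the non-commutative side, Drozd and Gavran \cite{DGav} extended Kahn's method and obtained examples of tame orders. We answer the question in full over the complex numbers.

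\smallskip
\noindent
\textbf{Theorem} (see Theorem \ref{T:Main}). \emph{Let $\Lambda$ be an algebra which is free of finite rank over $T=\CC\llbracket x,y\rrbracket$. Then $\Lambda$ is Cohen--Macaulay tame if the following two conditions hold, and Cohen--Macaulay wild otherwise.}
\begin{enumerate}
\item[(N)] \emph{For every prime $\idp\subset T$ of height one, $\Lambda_\idp$ is a nodal order.}
\item[(LC)] \emph{The log center $(Z,\Delta)$ of $\Lambda$ is log canonical.}
\end{enumerate}

\smallskip
Here $Z$ is the center of the order $H\supseteq\Lambda$ formed by the hereditary covers of the orders $\Lambda_\idp$. A curve in $\Spec Z$ has coefficient $1$ in $\Delta$ if $\Lambda$ differs from $H$ along it. Otherwise it has coefficient $1-1/e$, where $e$ is the ramification index of $H$.

Commutative algebras are not excluded, but our subject is the non-commutative case. There one meets ramification, Brauer classes and arbitrary one-dimensional orders as transversal singularities. The theorem says that nodal orders are the only transversal singularities compatible with tameness. It also says that neither the Brauer class nor the combinatorial pattern of the nodal gluing affects the representation type. The residue fields of the orders $\Lambda_\idp$ are not algebraically closed, so the classification of semi-simple nodal pairs over an arbitrary field from \cite{BDreal} is an ingredient of the proof.

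The paper is organized in the following way.

\smallskip
\noindent
In Section \ref{S:Basic}, we define the log center and fix the meaning of the words tame and wild.

\smallskip
\noindent
In Section \ref{S:Bimodules}, we show that a Cohen--Macaulay module obtained from a small extension class remembers this class. This gives a linear criterion of wildness, Corollary \ref{C:Criterion}.

\smallskip
\noindent
Necessity of (N) is proved in Section \ref{S:CodimOne}. The key statement is Theorem \ref{T:Recognition}, which recognizes nodal orders by the extensions between their lattices.

\smallskip
\noindent
Section \ref{S:Hereditary} treats orders which are hereditary in codimension one, and Section \ref{S:Branches} proves necessity of (LC) in general.

\smallskip
\noindent
In Section \ref{S:Classification}, we prove tameness by a reduction to finite length modules over an auxiliary nodal order, and give examples.

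\smallskip
\noindent
\emph{List of notation}.
\begin{itemize}
\item $\idm$ is the maximal ideal of $T$ and $U=\Spec T\setminus\{\idm\}$. Whenever an element $0\ne t\in\idm$ has been chosen, $O=\CC\llbracket t\rrbracket$ and $K=\CC(\!(t)\!)$.
\item $\FF=\CC\langle z_1,z_2\rangle$ is the free algebra. Unlabeled tensor products and dimensions are taken over $\CC$.
\item For a ring $\Gamma$, we write $\Gamma^\circ$ for the opposite ring and $\Up_a(\Gamma)\subseteq M_a(\Gamma)$ for the ring of upper triangular matrices.
\item A \emph{representation embedding} is a functor which preserves indecomposability and sends non-isomorphic objects to non-isomorphic ones.
\item ``Almost all'' means all but finitely many.
\end{itemize}

\section{Basic features of two-dimensional orders}\label{S:Basic}

An order over a discrete valuation ring is a finite torsion free algebra $A$ with semi-simple rational envelope. It is \emph{nodal} if it has a hereditary overorder $H$ such that $\rad(H)=\rad(A)$ and the $A$-module $H\otimes_AV$ has length at most two for every simple $A$-module $V$. The order $H$ is unique and is called the \emph{hereditary cover} of $A$. An order is nodal if and only if its completion is; see \cite[Section 2]{BDreal}.

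From now on, $\Lambda$ is a $T$-algebra which is free of finite rank over $T$. We call it a \emph{two-dimensional order}, without imposing semi-simplicity of the rational envelope in advance. The category $\CM(\Lambda)$ consists of the left $\Lambda$-modules which are free of finite rank over $T$. It is a Krull--Schmidt category, and restriction to $U$ identifies it with the category of torsion free coherent $\Lambda|_U$-modules. In particular, a Cohen--Macaulay module is the intersection of its localizations at primes of height one, and finitely many of these can be changed at will.

\begin{definition}
Assume that $\Lambda$ satisfies (N). Let $H_\idp$ be the hereditary cover of $\Lambda_\idp$ and $H=\bigcap_\idp H_\idp$. The center $Z$ of $H$ is a finite product of normal local domains. For a height one prime $\idq$ of $Z$ lying over $\idp$, the completion $\widehat H_\idq$ is a direct factor of $\widehat H_\idp$. Its \emph{ramification index} $e_\idq$ is given by $\rad(\widehat H_\idq)^{e_\idq}=\idq\widehat H_\idq$. We call $\idq$ a \emph{singular branch} if $\widehat H_\idq\not\subseteq\widehat\Lambda_\idp$. The \emph{log center} of $\Lambda$ is the pair $(Z,\Delta)$, where
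\[
\Delta=\Delta_\Lambda=\sum_{\idq\ \mathrm{singular}}[\idq]+\sum_{\idq\ \mathrm{not\ singular}}\Bigl(1-\frac1{e_\idq}\Bigr)[\idq].
\]
\end{definition}

The notions log canonical (lc) and Kawamata log terminal (klt) are understood in the numerical sense of \cite[Section 4.1]{KM}, so that no $\mathbb Q$-Cartier hypothesis is needed. They are imposed on every component of $Z$.

For a smooth affine complex curve $\Spec R$, put $\Lambda_R=\Lambda\otimes_TR\llbracket x,y\rrbracket$. A finitely generated $\Lambda_R$-module $\kM$ has a \emph{fiber} $\kM_b=\kM/\idm_b\kM$ at each closed point $b$. Since $\kM$ has finitely many associated primes, it has no $\idm_b$-torsion for almost all $b$. Hence, kernels and modules of homomorphisms commute with passing to almost all fibers.

\begin{definition}
A \emph{family} is a finitely generated $\Lambda_R$-module which is projective over $R\llbracket x,y\rrbracket$.
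\begin{enumerate}
\item[(i)] $\Lambda$ is \emph{tame} if there are countably many families whose fibers exhaust the indecomposable objects of $\CM(\Lambda)$. This includes finite and countable type.
\item[(ii)] $\Lambda$ is \emph{wild} if there is a $(\Lambda$--$\FF)$-bimodule $\kM$, free of finite rank over $T\otimes\FF$, such that $\kM\otimes_\FF-$ is a representation embedding of the category of finite-dimensional $\FF$-modules into $\CM(\Lambda)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{L:Summands}
Suppose that there are countably many finitely generated modules over rings $\Lambda_R$ such that every indecomposable object of $\CM(\Lambda)$ is a direct summand of a Cohen--Macaulay fiber of one of them. Then $\Lambda$ is tame.
\end{lemma}

\begin{proof}
Let $\kM$ be one of these modules. We may delete finitely many points of the curve, since the summands of their fibers can be put into constant families. So we may assume that infinitely many fibers are Cohen--Macaulay. By the local criterion of flatness, we may then assume that $\kM$ is a family. We may also assume that $\End(\kM)_b=\End(\kM_b)$ for all $b$.

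Consider the finite $R$-algebra $\End(\kM)/\idm\End(\kM)$. Over the algebraic closure of the fraction field of $R$, decompose $1$ into primitive orthogonal idempotents. The corresponding corner rings are sums of scalars and a nilpotent ideal. After shrinking the curve and passing to a finite cover, the idempotents and these decompositions are defined over $R$. So the idempotents are primitive in every fiber. They lift to $\End(\kM)$ by completeness, and split $\kM$ into families with indecomposable fibers.
\end{proof}

\begin{lemma}\label{L:Exclusive}
No order is both tame and wild.
\end{lemma}

\begin{proof}
Otherwise $\Lambda$, the countably many families and the bimodule $\kM$ are all defined over a countable subfield $k\subset\CC$. One-dimensional $\FF$-modules give pairwise non-isomorphic indecomposable modules $M(z)$, $z\in\CC^2$. Choose $z$ with coordinates algebraically independent over $k$, and let $M(z)$ be the fiber of one of the families at $b$. As $k(b)$ has transcendence degree at most one over $k$, some automorphism $\theta$ of $\CC$ fixes $k(b)$ and moves $z$. Applying $\theta$ to all coefficients, we get $M(\theta z)\cong M(z)$, a contradiction.
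\end{proof}

\section{Small extensions and bimodule problems}\label{S:Bimodules}

Let $R_1,R_2$ be finite-dimensional $\CC$-algebras and $\mathcal B$ be a finite-dimensional $(R_2$--$R_1)$-bimodule. An \emph{element} of $\mathcal B$ is a triple $(P_1,P_2,\xi)$, where $P_i$ is a finitely generated projective right $R_i$-module and $\xi\in\mathcal B(P_1,P_2):=\Hom_{R_1}(P_1,P_2\otimes_{R_2}\mathcal B)$. Morphisms are pairs $(g_1,g_2)$ with $g_2\xi=\xi'g_1$. We use Drozd's theorem \cite{DrozdTW,CB} in the following form.

\begin{theorem}\label{T:Drozd}
One of the following statements is true.
\begin{enumerate}
\item[(a)] There are $P_1,P_2$ and $\xi\in\mathcal B(P_1,P_2)\otimes\FF$ such that $V\mapsto(P_1\otimes V,P_2\otimes V,\xi_V)$ is a representation embedding of the category of finite-dimensional $\FF$-modules. We then say that $\mathcal B$ is wild.
\item[(b)] For all $P_1,P_2$, the indecomposable elements in $\mathcal B(P_1,P_2)$ lie, up to isomorphism, in finitely many one-parameter families.
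\end{enumerate}
\end{theorem}

In case (b), taking direct sums shows that all orbits of $\Aut(P_1)\times\Aut(P_2)$ in $\mathcal B(P_1,P_2)$ meet the image of a variety, possibly reducible, whose dimension is at most the number of indecomposable summands of $P_1$.

Fix $X,Y\in\CM(\Lambda)$ and $0\ne t\in\idm$. Let $\kE$ be a quotient of the $(\End(Y)$--$\End(X))$-bimodule $\Ext^1_\Lambda(X,Y)$ which is free of finite rank over $O$. For $N\ge1$, we view $\kE/t^N\kE$ as a bimodule over the finite-dimensional algebras $\End(Y)/\idm^k\End(Y)$ and $\End(X)/\idm^k\End(X)$ with $k\gg0$. Its elements are triples $(X_1,Y_1,\xi)$ with $X_1\in\add X$ and $Y_1\in\add Y$. The next proof refines Maranda's classical argument for lattices.

\begin{proposition}\label{P:Small}
If $\kE/t^N\kE$ is wild for some $N$, then $\Lambda$ is wild.
\end{proposition}

\begin{proof}
For $M_1,M_2\in\add(X\oplus Y)$, consider the map
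\[
d:\Hom_T(M_1,M_2)\lar\Hom_T\bigl(\Lambda,\Hom_T(M_1,M_2)\bigr),\qquad (dg)(a)=ag-ga.
\]
As $M_1$ is free over $T$, the group $\Ext^1_\Lambda(M_1,M_2)$ is the quotient of the module of $T$-linear derivations by the image of $d$. By additivity, there is a number $c$, independent of $M_1$ and $M_2$, such that $t^c$ kills the $t$-power torsion of the cokernel of $d$.

Take an element $\xi$ over $\FF$ as in Theorem \ref{T:Drozd}(a), with terms $X_0$ and $Y_0$, and represent its coefficients by derivations $\Lambda\to\Hom_T(X_0,Y_0)$. For each $V$, this gives a derivation $\delta_V$ of $\Lambda$ with values in $\Hom_T(X_0\otimes V,Y_0\otimes V)$. Let $E(V)$ be the $T$-module $(X_0\oplus Y_0)\otimes V$ with the action of $\Lambda$ perturbed by $t^{N+c}\delta_V$. The functor $E$ is given by a bimodule which is free over $T\otimes\FF$. We show that it is a representation embedding.

Let $g:E(V_1)\to E(V_2)$ be a homomorphism. Put $X_i=X_0\otimes V_i$, $Y_i=Y_0\otimes V_i$ and $M_i=X_i\oplus Y_i$. For a $T$-linear map $f:M_1\to M_2$, put $z(f)=f\delta_{V_1}-\delta_{V_2}f$. Then $dg=t^{N+c}z(g)$. Hence, $t^cz(g)=dh$ for some $h$, and $g_0=g-t^Nh$ is a homomorphism of the unperturbed modules $M_1\to M_2$. Moreover,
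\[
t^cz(g_0)=dh-t^{N+c}z(h).
\]
It follows that $z(h)$ is a derivation, and that the class of $z(g_0)$ in $\Ext^1_\Lambda(M_1,M_2)$ is divisible by $t^N$ modulo $t$-power torsion.

Let $g_X:X_1\to X_2$, $g_Y:Y_1\to Y_2$ and $f:Y_1\to X_2$ be components of $g_0$. The $(X_1,Y_2)$-component of the congruence just obtained says that $(g_X,g_Y)$ is a morphism of elements $\xi_{V_1}\to\xi_{V_2}$. The $(Y_1,Y_2)$-component shows that $f$ lies in the radical of $\CM(\Lambda)$. Indeed, otherwise $\xi_{V_2}$ would vanish on a non-zero summand of $X_2$, and so would have an indecomposable summand with zero $Y$-term. This is impossible, since its indecomposable summands have the form $\xi_V$ and $Y_0\ne0$.

Thus, $g_0\equiv g$ modulo $t$, and $g_0$ is triangular modulo the radical. If $g$ is an isomorphism, then $\dim V_1=\dim V_2$ and $(g_X,g_Y)$ is an isomorphism, so $V_1\cong V_2$. If $V_1=V_2$ is indecomposable, then $(g_X,g_Y)$ is invertible or nilpotent as an endomorphism of $\xi_{V_1}$. Accordingly, $g$ is invertible or nilpotent modulo $\idm$. Hence, $E(V_1)$ is indecomposable.
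\end{proof}

Put $W=K\otimes_O\kE$. For a matrix $\xi\in M_{b\times a}(W)$, put
\[
\kT(\xi)=M_b\bigl(\End(Y)\bigr)\,\xi+\xi\,M_a\bigl(\End(X)\bigr).
\]

\begin{corollary}\label{C:Criterion}
Let $\kU$ be a non-empty Zariski open subset of a finite-dimensional affine $\CC$-subspace of $M_{b\times a}(W)$ with direction space $\kU_0$. Assume that for all $\xi\in\kU$, the codimension of $\kU_0\cap\kT(\xi)$ in $\kU_0$ exceeds $a\cdot\rk_TX$. Then $\Lambda$ is wild.
\end{corollary}

\begin{proof}
Multiplying by a power of $t$, we may assume that $\kU\subset M_{b\times a}(\kE)$. For each $N$, the dimension of $\kU_0\cap\bigl(\kT(\xi)+t^NM_{b\times a}(\kE)\bigr)$ is constant on a dense open subset $\kU_N\subseteq\kU$. As $\CC$ is uncountable, some $\xi$ lies in all the $\kU_N$. By Krull's intersection theorem, this constant equals $\dim(\kU_0\cap\kT(\xi))$ for $N\gg0$.

Fix such an $N$, large enough for $\kU$ to embed into $M_{b\times a}(\kE/t^N\kE)$. The tangent space at $\eta$ to the orbit of $\eta$ is the image of $\kT(\eta)$. Hence, every orbit meets $\kU_N$ in codimension greater than $a\cdot\rk_TX$. So $\kU_N$ cannot be covered by orbits parametrized by a variety of dimension at most $a\cdot\rk_TX$. This excludes case (b) of Theorem \ref{T:Drozd}, and Proposition \ref{P:Small} applies.
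\end{proof}

We shall produce such sets $\kU$ using the matrices
\begin{equation}\label{E:Lambda}
\lambda_a=\mathsf{diag}(t^{-m},t^{-2m},\dots,t^{-am}),\qquad m\gg0.
\end{equation}
If $s$ is a matrix over an $O$-algebra, then the entries of $\lambda_a^{-1}s\lambda_a$ below the diagonal are divisible by $t^m$. This way of passing to a Borel subgroup is borrowed from the theory of Luna and Vust \cite{LV}.

\section{Nodality in codimension one}\label{S:CodimOne}

\begin{proposition}\label{P:Radical}
Assume that $\Lambda$ is not wild. Let $\idp\subset T$ be a prime of height one and $X,Y\in\CM(\Lambda)$. Then $\Ext^1_\Lambda(X,Y)_\idp$ is annihilated by $\rad\End(X_\idp)$ and by $\rad\End(Y_\idp)$.
\end{proposition}

\begin{proof}
The two assertions are proved in the same way, with rows and columns interchanged. Suppose that the first one fails. Then it fails for $W=\Ext^1_\Lambda(X,Y)_\idp\otimes_TT/\idp^k$ with some $k$. Choose $t\in\idm\setminus\idp$ and let $\kE$ be the image of $\Ext^1_\Lambda(X,Y)$ in $W$. Then $W=K\otimes_O\kE$. The rings $\End(X_\idp)$ and $\End(Y_\idp)$ act on $W$ through finite-dimensional $K$-algebras $B_X$ and $B_Y$.

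Let $\mathfrak r=\rad(B_X)$. The $B_Y$-module $W\mathfrak r/W\mathfrak r^2$ is non-zero, and it is a quotient of a sum of copies of $W/W\mathfrak r$. Hence, there are sub-bimodules $W_3\subset W_2\subseteq W_1\subset W_0$ of $W$ such that $W'=W_2/W_3$ and $W''=W_0/W_1$ are simple bimodules on which $B_Y$ acts through the same simple quotient $C$. Let $C'$ and $C''$ be the simple quotients of $B_X$ acting on $W'$ and $W''$.

For $a=a'+a''$, let $\kV\subseteq M_{b\times a}(W)$ be the $K$-space of matrices whose first $a'$ columns have entries in $W_2$ and whose other columns have entries in $W_0$. For $\eta\in\kV$, put
\[
\kV_\eta=\Up_b(B_Y)\,\eta+\eta\,\Up_a(B_X)\subseteq\kV.
\]

\head{Claim} For suitable $a',a'',b$, we have $\kV_\eta\ne\kV$ for all $\eta\in\kV$.

\head{Proof} On the quotient $M_{b\times a'}(W')\oplus M_{b\times a''}(W'')$ of $\kV$, the triangular matrices act through $\Up_b(C)$, $\Up_{a'}(C')$ and $\Up_{a''}(C'')$. Indeed, adding one of the first $a'$ columns to one of the last $a''$ has no effect modulo $W_1$. We have $(\dim_KW')^2\ge\dim_KC\cdot\dim_KC'$, and similarly for $W''$. Let $b^2\dim_KC$, $a'^2\dim_KC'$ and $a''^2\dim_KC''$ be asymptotically equal to a large number $n$. Then the quotient has dimension at least $2n+o(n)$, while the image of $\kV_\eta$ has dimension at most $\frac32n+o(n)$. \qed

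\smallskip
Put $\kV_O=\kV\cap M_{b\times a}(\kE)$. Let $\kU'$ be a $\CC$-linear complement of $t^m\kV_O$ in $\kV_O$ and $\kU=\kU_0=\lambda_b\,\kU'\lambda_a^{-1}$. For $\xi=\lambda_b\eta\lambda_a^{-1}\in\kU$, we have
\[
\lambda_b^{-1}\kT(\xi)\lambda_a\subseteq\kV_\eta+t^mM_{b\times a}(\kE).
\]
The intersection of the right-hand side with $\kV_O$ is $(\kV_\eta\cap\kV_O)+t^m\kV_O$. By the claim, it has codimension at least $m$ in $\kV_O$. For $m>a\cdot\rk_TX$, Corollary \ref{C:Criterion} shows that $\Lambda$ is wild.
\end{proof}

The next result holds for any residue field. The overorder constructed in its proof is an instance of the rejection procedure of Drozd and Kirichenko \cite{DK}.

\begin{theorem}\label{T:Recognition}
Let $A$ be an order over a complete discrete valuation ring. Assume that for all $A$-lattices $X$ and $Y$, the group $\Ext^1_A(X,Y)$ is annihilated by $\rad\End(X)$ and by $\rad\End(Y)$. Then $A$ is nodal.
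\end{theorem}

\begin{proof}
Put $J=\rad(A)$. Injectivity is understood in the exact category of lattices, so injective lattices are the duals of projective ones. An indecomposable injective lattice $I$ has a unique minimal overmodule $I^+$. Every map from $I$ to a lattice which is not a split monomorphism extends to $I^+$.

Let $X$ be indecomposable and non-projective, with projective cover
\begin{equation}\label{E:AR}
0\lar Y\lar P\lar X\lar0.
\end{equation}
A map $X'\to X$ which is not a split epimorphism lies in $\rad\End(X'\oplus X)$, so it lifts to $P$. Thus, (\ref{E:AR}) is an almost split sequence, and $Y$ is indecomposable and non-injective. Dually, the injective hull of any indecomposable non-injective lattice gives an almost split sequence. Hence, $P$ is also injective. Let $\mathfrak B$ be the class of indecomposable summands of all these $P$, and $\mathfrak X$ be the class of the remaining indecomposable lattices.

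\head{Claim 1} If a maximal submodule $L'$ of an indecomposable lattice $L$ has an indecomposable injective summand $I$, then $L'=I$ and $L=I^+$.

\head{Proof} Write $L'=I\oplus C$ and let $\bar I$ be the pure closure of $I$ in $L$. We have $\bar I\ne I$, since otherwise $I$ would split off $L$. As $\bar I\cap L'=I$, we get $\bar I=I^+$ and $L=\bar I\oplus C$. \qed

\head{Claim 2} For $B\in\mathfrak B$, the lattice $B^+$ has no projective summands, $JB^+=JB$, and $B^+/JB$ has length two. For $X\in\mathfrak X$, we have $JX\in\mathfrak X$, and every submodule strictly between $JX$ and $X$ belongs to $\mathfrak B$.

\head{Proof} Consider (\ref{E:AR}) and a maximal submodule $X'\subset X$. Its preimage in $P$ has the form $JP_1\oplus P_2$, where $P=P_1\oplus P_2$ and $P_1$ is indecomposable. The inclusion $X'\subset X$ lifts to $P$, so $JP_1\oplus P_2\cong Y\oplus X'$.

Suppose that $P$ is decomposable. Then $P_2\ne0$, and $P_2$ is a summand of $X'$ because $Y$ is not injective. By Claim 1, $X'\cong P_2$ is indecomposable, $X=(X')^+$ and $JP_1\cong Y$. So $P$ has two indecomposable summands, $X/JX$ has length two, and all maximal submodules of $X$ lie in $\mathfrak B$. Either summand $B$ of $P$ can play the role of $P_1$ or of $P_2$. Hence, $B^+\cong X$ and $JB^+=JB\cong Y$.

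Suppose that $P$ is indecomposable. Then $X$ has a simple top and $JP=Y\oplus C$ with $C\cong JX$. If $C$ were not pure in $P$, its pure closure would not lie in $JP$ and so would equal $P$, which is impossible as $Y\ne0$. Hence, $X_2=P/C$ is a non-projective lattice with simple top. By (\ref{E:AR}) for $X_2$, the lattice $C$ is indecomposable and non-injective. The map $P\to X\oplus X_2$ is injective with simple cokernel. So $P^+=X\oplus X_2$, and $JP^+=JP$ since both have colength two in $P^+$.

It remains to consider a projective $X\in\mathfrak X$. If $C$ is an indecomposable summand of $JX$, then $C\to X$ is irreducible. So $C$ is injective, as otherwise $X$ would occur in the almost split sequence starting at $C$. By Claim 1, $JX=C$ and $X=C^+$. Since $C^+$ is projective, $C\notin\mathfrak B$. \qed

\smallskip
Write $A=\bigoplus P_i$ with $P_i$ indecomposable. Put $P_i^\sharp=P_i^+$ if $P_i\in\mathfrak B$ and $P_i^\sharp=P_i$ otherwise. Let $H=\bigoplus P_i^\sharp$, viewed inside the rational envelope of $A$. Then $H\in\add\mathfrak X$ and $JH=J$. For $X\in\add\mathfrak X$, every map $A\to X$ extends to $H$, which means that $HX\subseteq X$. Hence, $H$ is an overorder of $A$. Since $HP_i=P_i^\sharp$, its indecomposable lattices are exactly those of $\mathfrak X$.

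By Claim 2 and Nakayama's lemma, $JX$ is the unique maximal $H$-submodule of any $X\in\mathfrak X$. Therefore, $\rad(H)=JH=J$. Moreover, the $J^iX$ are the only $H$-submodules of finite colength in $X$. Any submodule is an intersection of submodules of finite colength, so the rational hull of $X$ is simple. The projective cover of $X$ over $H$ is indecomposable and so also has a simple rational hull. Hence, it is isomorphic to $X$, and $H$ is hereditary. Finally, $H\otimes_A(P_i/JP_i)=P_i^\sharp/JP_i$ has length at most two.
\end{proof}

\begin{corollary}\label{C:N}
If $\Lambda$ is not wild, then it satisfies \emph{(N)}.
\end{corollary}

\begin{proof}
By Proposition \ref{P:Radical}, $\idp$ kills $\Ext^1_\Lambda(X,Y)_\idp$. So all these extension groups are torsion, and the rational envelope of $\Lambda$ is semi-simple. Any $\widehat\Lambda_\idp$-lattice is a direct summand of one with free rational hull, and the latter is the completion of $X_\idp$ for some $X\in\CM(\Lambda)$. Hence, Theorem \ref{T:Recognition} applies to $\widehat\Lambda_\idp$.
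\end{proof}

\section{Orders which are hereditary in codimension one}\label{S:Hereditary}

Let $S$ be a complete normal local $\CC$-algebra of dimension two with residue field $\CC$ and punctured spectrum $U_S$. A \emph{cover} of $S$ is a finite normal local extension which is \'etale over $U_S$. For a resolution $\widetilde Y\to\Spec S$ whose reduced exceptional curve $E$ has simple normal crossings, put $p(S)=\dim H^1(E,\kO_E)$. We need the following known facts.

\begin{theorem}\label{T:Covers}
\begin{enumerate}
\item[(a)] Each class in $H^2(U_S,\mu_n)$ vanishes on some cover.
\item[(b)] If $S$ is klt, it has a regular cover. If $S$ is lc but not klt, it has a cover which is simple elliptic or a cusp. All further covers are then of this kind and have $p=1$.
\item[(c)] If $S$ is not lc, it has a cover all of whose covers have $p\ge2$.
\end{enumerate}
\end{theorem}

\begin{proof}[References]
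Part (b) is the classification of log canonical surface singularities \cite[Chapter 4]{KM}. The ring $S$ is algebraizable \cite{ArtinAlg}. The covers of $U_S$ and its cohomology with finite coefficients agree with those of the link $L$, by the usual comparison theorems and \cite{Fujiwara}. The link is an irreducible graph manifold \cite{Neumann}, so $\pi_2(L)=0$. The group $\pi_1(L)$ is good in the sense of Serre \cite{WZ,AFW}. This gives (a).

If $\pi_1(L)$ is virtually solvable, then $S$ is lc \cite{Wagreich,Kawamata}. Otherwise $L$ has finite covers with arbitrarily large first Betti number \cite{Luecke,AFW}. This number does not decrease in finite covers, and it is at most $2p$ by \cite{Mumford}. This gives (c).
\end{proof}

Let a finite group $G$ act on $S$, let $c\in Z^2(G,\CC^*)$, and let $S*_cG$ be the crossed product. On a scheme with a $G$-action, an \emph{equivariant} sheaf will mean a module over $\kO*_cG$. The forgetful functor has a two-sided adjoint $\Ind$, with $\Ind\kL=\bigoplus_gg^*\kL$. Every equivariant sheaf $\kM$ is a direct summand of $\Ind\kM$.

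In this section, $H$ is a two-dimensional order which is hereditary in codimension one and has a local center $Z$. For orders of finite type, the following construction is due to Artin \cite{Artin} and to Reiten and Van den Bergh \cite{RVdB}; see also \cite[Section 5]{CHI}.

\begin{proposition}\label{P:Structure}
There are a finite normal Galois extension $Z\subseteq S$ with group $G$ and ramification indices $e_\idq$, a cocycle $c$, and an $\kO_U$-linear equivalence between coherent $H|_U$-modules and equivariant coherent sheaves on $U_S$. One can choose $S$ to be regular if $(Z,\Delta_H)$ is klt, simple elliptic or a cusp if it is lc but not klt, and with $p(S)\ge2$ if it is not lc.
\end{proposition}

\begin{proof}
The divisor class group of $Z$ has a divisible subgroup of some finite index $m$, coming from the numerically trivial line bundles on a resolution \cite{Mumford}. Hence, for each $\idq$ with $e_\idq>1$, there are a Weil divisor $B$ and a rational function $f$ with divisor $m([\idq]-e_\idq B)$. Adjoining an $(me_\idq)$-th root of $f$ gives an extension which has ramification index $e_\idq$ at $\idq$ and is unramified at all other primes of height one. By Abhyankar's lemma, the compositum $S$ of these extensions has the required ramification.

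The canonical divisor of $S$ is the pull-back of $K_Z+\Delta_H$. So $S$ is klt or lc exactly when $(Z,\Delta_H)$ is \cite[Proposition 5.20]{KM}. We may replace $S$ by any cover which is Galois over $Z$, and every cover is dominated by such a one. So the last assertion follows from Theorem \ref{T:Covers}.

Define a sheaf of algebras $\kA$ on $U_S$ with a $G$-action by its stalks
\[
\kA_{\mathfrak s}=\sum_{i\in\ZZ}\rad(H_\idq)^i\otimes_{Z_\idq}\mathfrak s^{-i}S_{\mathfrak s},\qquad \mathfrak s\text{ lying over }\idq.
\]
Then $\kA$ is an Azumaya algebra, and taking invariants is an equivalence from $\kA*G$-modules to $H|_U$-modules. Both statements can be checked over the strict henselization $R$ of $Z_\idq$. There, $H$ is the stabilizer of a chain of lattices $L_0\supsetneq\dots\supsetneq L_e=\pi L_0$, where $e=e_\idq$ and $\pi$ is a uniformizer. The ring $S$ becomes a product of copies of $R[\varpi]$ with $\varpi^e=\pi$. On each copy, $\kA$ is the endomorphism ring of $\sum_iL_i\varpi^{-i}$. It is graded by the characters of the inertia group, and the components $\rad(H)^i\varpi^{-i}$ are invertible $H$-bimodules.

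Let $n$ be the degree of $\kA$. By Theorem \ref{T:Covers}(a), after enlarging $S$ we have $\kA=\mathcal End(\mathcal N)$ for a vector bundle $\mathcal N$ with trivial determinant. Then $g^*\mathcal N\cong\mathcal N\otimes\kL_g$ as $\kA$-modules, where $\kL_g^{\otimes n}$ is trivial. After enlarging $S$ once more, all the $\kL_g$ are trivial. Now each $g\in G$ lifts to a semi-linear automorphism of $\mathcal N$ inducing the given action on $\kA$. The lifts form a projective action with a cocycle in $S^*$. The group $1+\rad(S)$ is uniquely divisible, so the cocycle can be chosen in $\CC^*$. The functor $\mathcal Hom_\kA(\mathcal N,-)$ completes the equivalence.
\end{proof}

Choose a $G$-equivariant resolution $\widetilde Y\to\Spec S$ with exceptional curve $E$ as above. Call a vector bundle on $\widetilde Y$ \emph{flat} if its restriction to $E$ has a filtration whose factors are line bundles of degree zero on every component. As in \cite{Kahn}, we construct modules by lifting bundles from $E$.

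\begin{lemma}\label{L:Flat}
Equivariant vector bundles on $E$ lift to $\widetilde Y$, and so do extension classes between the restrictions of two equivariant bundles. Restriction to $U_S$ is fully faithful on flat bundles.
\end{lemma}

\begin{proof}
The lifting statements follow from the vanishing of $H^2$ on $\widetilde Y$ and on the thickenings of $E$, exactness of $G$-invariants, and Grothendieck's existence theorem. For the last statement, it suffices to show that a section $s$ of a flat bundle $\kV$ over $U_S$ has no poles. Let $F$ be the smallest effective exceptional divisor such that $s$ is a section of $\kV(F)$. If $F\ne0$, then some component $E_i$ of $F$ has $F\cdot E_i<0$. The bundle $\kV(F)|_{E_i}$ has no non-zero sections, which contradicts the minimality of $F$.
\end{proof}

If $p(S)\ge1$, then $E$ carries infinitely many line bundles of multidegree zero. Choose $\kL_1,\dots,\kL_6$ among them, lying in different $G$-orbits, and put
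\[
\kX=\Ind(\kL_1\oplus\kL_2\oplus\kL_3),\qquad\kY=\Ind(\kL_4\oplus\kL_5\oplus\kL_6).
\]
A non-trivial line bundle of multidegree zero on $E$ has $h^0=0$ and $h^1=p(S)-1$. By adjunction, there are no non-zero maps between $\kX$ and $\kY$ in either direction, and
\begin{equation}\label{E:Dimensions}
\dim\End_G(\kX)\le3|G|,\quad\dim\End_G(\kY)\le3|G|,\quad\dim\Ext^1_G(\kX,\kY)=9|G|\bigl(p(S)-1\bigr).
\end{equation}

\begin{theorem}\label{T:Hereditary}
The order $H$ is tame if $(Z,\Delta_H)$ is lc, and wild otherwise.
\end{theorem}

\begin{proof}
In the lc case, $S$ is regular, simple elliptic or a cusp. So its indecomposable Cohen--Macaulay modules lie in countably many one-parameter families \cite{Kahn,DGK}. Every indecomposable object of $\CM(S*_cG)$ is a summand of a module induced from one of them. The equivalence $\CM(S*_cG)\to\CM(H)$ has the form $\Hom(M',-)$, where $M'$ corresponds to $H$. So it can be applied to families, and it commutes with almost all fibers. By Lemma \ref{L:Summands}, $H$ is tame.

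In the other case, $p(S)\ge2$. By (\ref{E:Dimensions}), all orbits in $\Ext^1_G(\kX^n,\kY^n)$ have codimension at least $3|G|n^2$. Hence, the bimodule $\Ext^1_G(\kX,\kY)$ is wild. Put $R=\CC[w_1,w_2,w_3]$. As for any finitely generated algebra, some bimodule, free of finite rank over $R$, gives a representation embedding of finite-dimensional $R$-modules into $\FF$-modules. So we obtain $\kX_0\in\add\kX$, $\kY_0\in\add\kY$ and $\xi\in\Ext^1_G(\kX_0,\kY_0)\otimes R$ such that $V\mapsto\xi_V$ is a representation embedding.

There are no maps between $\kX_0$ and $\kY_0$, so taking the middle term of the extension $\xi_V$ is again a representation embedding. Lift $\kX_0$, $\kY_0$ and $\xi$ to $\widetilde Y$. The resulting extensions are flat, and they still give a representation embedding because their restrictions to $E$ do. By Lemma \ref{L:Flat} and Proposition \ref{P:Structure}, we get a representation embedding $V\mapsto M(V)$ into $\CM(H)$.

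It remains to realize it by a bimodule. Let $X,Y\in\CM(H)$ correspond to the lifts of $\kX_0,\kY_0$. We have exact sequences
\[
0\lar Y\otimes V\lar M(V)\lar X\otimes V\stackrel{\Phi_V}\lar H^1(U,Y)\otimes V,
\]
where $\Phi\in\Hom_H\bigl(X,H^1(U,Y)\bigr)\otimes R$. Every element of $H^1(U,Y)$ is killed by a power of $\idm$. So $\Phi$ factors through a finite-dimensional quotient of $X$ and a finite-dimensional subspace of $H^1(U,Y)$, and can be viewed as a matrix over $R$.

Choose a maximal ideal $\mathfrak n\subset R$ at which this matrix has maximal rank, and put $\bar R=R/\mathfrak n^2$. Over $\bar R$, the matrix is equivalent to a constant one. Hence, $M(\bar R)$ is flat over $\bar R$, and $M(V)=M(\bar R)\otimes_{\bar R}V$ for all $\bar R$-modules $V$. Since $M(R/\mathfrak n)$ is free over $T$, the module $M(\bar R)$ is free over $T\otimes\bar R$. The algebra $\bar R$ is wild, so $H$ is wild.
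\end{proof}

\section{Singular branches of tame orders}\label{S:Branches}

Assume throughout this section that $\Lambda$ is not wild. Then (N) holds, and $\Lambda_\idp$ is hereditary for almost all $\idp$. Choose $t\in\idm$ outside the exceptional primes. For $X\in\CM(\Lambda)$, let $\underline{\End}(X)$ be the quotient of $\End(X)$ by the maps factoring through projective modules. It is finite over $O$. Put $B=K\otimes_O\underline{\End}(X)$, and let $\Sigma\subset B$ be the image of $\End(X)$.

\begin{lemma}\label{L:Inequalities}
Let $\Sigma_1\supseteq\Sigma$ be an $O$-order in $B$ with radical $J$. Put $\bar\Sigma_1=\Sigma_1/J$, $\bar\Sigma=\Sigma/(\Sigma\cap J)$ and $N=J/\bigl((\Sigma\cap J)+J^2\bigr)$. Then
\[
\dim\bar\Sigma_1\le2\dim\bar\Sigma\qquad\text{and}\qquad4\dim N\le3\dim\bar\Sigma.
\]
\end{lemma}

\begin{proof}
Let $Y$ be the kernel of a surjection from a free module onto $X$, and let $\iota\in\Ext^1_\Lambda(X,Y)$ be the class of the resulting sequence. Let $\kE$ be the quotient of $\Ext^1_\Lambda(X,Y)$ by its $t$-power torsion. The map $B\to W$, $\beta\mapsto\iota\beta$, is injective. We apply Corollary \ref{C:Criterion} to matrices $\xi=\lambda_a\iota u$, where $u$ is an invertible element of an affine subspace of $M_a(\Sigma_1)$ with direction space $\kU'$.

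Let $z\in\kU'$ be such that $\lambda_a\iota z=y\xi+\xi s$, with $y\in M_a(\End(Y))$ and $s\in M_a(\Sigma)$. Then
\begin{equation}\label{E:Tangent}
z=pu+us,\qquad\text{where }p=(z-us)u^{-1}\in M_a(\Sigma_1)\text{ and }\iota p=\lambda_a^{-1}y\lambda_a\iota.
\end{equation}
For $i>j$, we get $\iota p_{ij}\in t^m\kE$. The set of $\beta\in B$ with $\iota\beta\in\kE$ is an $O$-lattice. So for $m\gg0$, the matrix $p$ is upper triangular modulo $J^2$.

For the first inequality, let $u$ run through a linear complement $\kU'$ of $M_a(J)$ in $M_a(\Sigma_1)$. By (\ref{E:Tangent}), the admissible $z$ form a subspace of codimension at least
\[
a^2\dim\bar\Sigma_1-\tfrac{a(a+1)}2\dim\bar\Sigma_1-a^2\dim\bar\Sigma.
\]
If the inequality failed, this would grow quadratically in $a$, and $\Lambda$ would be wild.

For the second inequality, put $a=3n$ and divide matrices into blocks of size $n\times n$. Choose a linear complement of $(\Sigma\cap J)+J^2$ in $J$. Let $\kU'$ consist of the matrices with entries in this complement which vanish outside the blocks $(2,1)$ and $(3,2)$. Take $u=1+v$ with $v\in\kU'$.

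Reducing (\ref{E:Tangent}) modulo $J$, we find $s_0\in\Up_a(\Sigma)$ such that $p-s_0\in M_a(J)$ and $s+s_0\in M_a(\Sigma\cap J)$. Hence,
\[
z\equiv(p-s_0)+s_0v-vs_0\quad\text{in }M_a(N).
\]
The first summand vanishes below the diagonal. Let $d_1,d_2,d_3\in\Up_n(\bar\Sigma)$ be the images of the diagonal blocks of $s_0$. Then $z_{21}=d_2v_{21}-v_{21}d_1$ and $z_{32}=d_3v_{32}-v_{32}d_2$ in $M_n(N)$. So the admissible $z$ have codimension at least $2n^2\dim N-\frac32n(n+1)\dim\bar\Sigma$, and we conclude as before.
\end{proof}

\begin{theorem}\label{T:LC}
If $\Lambda$ is not wild, then it satisfies \emph{(LC)}.
\end{theorem}

\begin{proof}
Each singular branch $\idq$ has an indecomposable $\widehat H_\idq$-lattice $L_\idq$ which is not projective over $\widehat\Lambda_\idp$. To see this, let $e\in\widehat\Lambda_\idp$ be a primitive idempotent. If an indecomposable summand of $\widehat H_\idq e$ is projective over $\widehat\Lambda_\idp$, then it has a simple top, so $\widehat\Lambda_\idp e$ projects isomorphically onto it. This forces $\widehat\Lambda_\idp e=\widehat H_\idq e$. If this happened for all $e$ with $\widehat H_\idq e\ne0$, the branch would not be singular.

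Enlarge $H$ along every singular branch to the maximal order stabilizing $L_\idq$. Fix a component of the center, again denoted by $Z$, and let $H'$ be the corresponding factor of the enlarged order. Then $\CM(H')$ is a full subcategory of $\CM(\Lambda)$. By Theorem \ref{T:Hereditary}, $(Z,\Delta_{H'})$ is lc. If $Z$ has no singular branches, we are done.

Otherwise, apply Proposition \ref{P:Structure} to $H'$. Let $D\subset\Spec S$ be the reduced preimage of the singular branches, $\widetilde D$ be its normalization and $r\ge1$ be the number of its branches. The pull-back of $K_Z+\Delta_\Lambda$ is $K_S+D$. So it suffices to show that $S$ is regular and that $D$ is smooth or a node.

Let $X\in\CM(H')$ correspond to an equivariant bundle $\kM$ on $U_S$. Along a non-singular branch, $X$ is projective over $\Lambda$. Along a singular branch $\idq$, its completion is a sum of copies of $L_\idq$. There, the endomorphisms factoring through projective modules form exactly the radical. They lie in it since $L_\idq$ is not projective, and the converse follows from Proposition \ref{P:Radical}, applied to the class $\iota$. Hence, $B$ is the algebra of equivariant endomorphisms of the fibers of $\kM$ at the generic points of $D$.

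\head{Case 1} $S$ is simple elliptic or a cusp. Let $\kM$ be a lift of the bundle $\kX$ from (\ref{E:Dimensions}) to $\widetilde Y$. Let $\Sigma_1$ be the ring of equivariant endomorphisms of its pull-back along $\widetilde D\to\widetilde Y$. By Lemma \ref{L:Flat}, $\Sigma\subseteq\Sigma_1$. The algebra $\bar\Sigma_1$ consists of the equivariant endomorphisms of the fibers at the $r$ closed points of $\widetilde D$. By adjunction, $\dim\bar\Sigma_1=9r|G|$. These points map to $E$, so the map $\End(X)\to\bar\Sigma_1$ factors through $\End_G(\kX)$. Hence, $\dim\bar\Sigma\le3|G|$. This contradicts Lemma \ref{L:Inequalities}.

\head{Case 2} $S$ is regular. Take $\kM=\Ind\kO$. Then $\Sigma=(\kO_D*_cG)^\circ$, and we put $\Sigma_1=(\kO_{\widetilde D}*_cG)^\circ$. Let $\mathfrak n=\rad(\kO_D)$ and $\mathfrak j=\rad(\kO_{\widetilde D})$. We have
\[
\dim\bar\Sigma=|G|,\qquad\dim\bar\Sigma_1=r|G|,\qquad\dim N=|G|\cdot\dim\mathfrak j/(\mathfrak n+\mathfrak j^2).
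\]
By Lemma \ref{L:Inequalities}, $r\le2$ and $\mathfrak n\to\mathfrak j/\mathfrak j^2$ is surjective. So $D$ is smooth or consists of two transversal smooth branches.
\end{proof}

\section{Classification of tame two-dimensional orders}\label{S:Classification}

\begin{lemma}\label{L:Involution}
Let $\bL\subseteq\bH$ be a nodal pair of finite-dimensional semi-simple algebras over $K=\CC(\!(t)\!)$. Then $\bH$ has a $K$-algebra automorphism $\sigma$ with $\sigma^2=1$ whose fixed ring is $\bL$.
\end{lemma}

\begin{proof}
All finite-dimensional division algebras over $K$ are commutative. If $\bL$ is basic, then by \cite[Theorem 5.8]{BDreal} the pair is a product of the following embeddings, where $F$ is a field and $F'=F(\sqrt d)$ is a quadratic extension:
\[
F=F,\qquad F\subset F\times F,\qquad F\subset F',\qquad F\times F\subset M_2(F),\qquad F'\subset M_2(F).
\]
For $\sigma$ we take, respectively, the identity, the swap, the Galois involution, conjugation by $\mathsf{diag}(1,-1)$ and conjugation by $\sqrt d$. In general, choose a full idempotent $e\in\bL$ with $e\bL e$ basic. Then $\bH$ is the endomorphism ring of the right $e\bH e$-module $\bL e\otimes_{e\bL e}e\bH e$, and we let $\sigma$ act on the second factor.
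\end{proof}

\begin{theorem}\label{T:Tame}
If $\Lambda$ satisfies \emph{(N)} and \emph{(LC)}, then it is tame.
\end{theorem}

\begin{proof}
If a component of $Z$ has no singular branches, the corresponding factor of $H$ is a direct factor of $\Lambda$, and it is tame by Theorem \ref{T:Hereditary}. So we may assume that every component has a singular branch.

Then $\Delta_\Lambda-\Delta_H$ is effective and non-zero on every component, so $(Z,\Delta_H)$ is klt. Proposition \ref{P:Structure} gives regular rings $S_i$ with groups $G_i$ and cocycles $c_i$. By (LC), the reduced preimage $D_i\subset\Spec S_i$ of the singular branches is smooth or a node. Put
\[
\mathfrak S=\prod_iS_i*_{c_i}G_i,\qquad\mathfrak D=\prod_i\kO_{D_i}*_{c_i}G_i.
\]
Let $M\in\CM(H)$ correspond to $\mathfrak S$. It is a progenerator at every prime of height one. Since Cohen--Macaulay $\mathfrak S$-modules are projective, $\CM(H)=\add M$.

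Choose $t\in\idm$ outside the singular branches. Put $\bH=\prod_\idq H_\idq/\rad(H_\idq)$, where $\idq$ runs through the singular branches. Let $\bL\subseteq\bH$ be the $K$-span of the image of $\Lambda$. This is a nodal pair. Let $\sigma$ be given by Lemma \ref{L:Involution} and $\bH^-$ be its $(-1)$-eigenspace. For an $\bH$-module $Q$, the twist $Q^\sigma$ coincides with $Q$ as a $\Lambda$-module. The functor $Q\mapsto Q^\flat=\Hom_H(M,Q)$ is an equivalence from $\bH$-modules to $K\otimes_O\mathfrak D$-modules.

A \emph{gluing datum} is a triple $\mathsf d=(Q,F_1,F_2)$, where $Q$ is a finite-dimensional $\bH$-module and $F_1\subset Q^\flat$, $F_2\subset(Q^\sigma)^\flat$ are full $\mathfrak D$-lattices. The projective covers of $F_1$ and $F_2$ over $\mathfrak S$ are induced by $H$-linear maps $\alpha_1:N_1\to Q$ and $\alpha_2:N_2\to Q^\sigma$ with $N_1,N_2\in\add M$. Put
\[
X(\mathsf d)=\ker\bigl((\alpha_1,-\alpha_2):N_1\oplus N_2\lar Q\bigr).
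\]
This $\Lambda$-module is Cohen--Macaulay, since $Q$ has no submodules of finite length. Up to isomorphism it depends only on $\mathsf d$, and it is additive in $\mathsf d$.

\head{Claim 1} An indecomposable $X\in\CM(\Lambda)$ is a summand either of $M$ or of $X(\mathsf d)$ for an indecomposable datum $\mathsf d$.

\head{Proof} We start from the description of $X$ by a triple, as in \cite{BDmemoir}. For $N\in\CM(H)$ and an $\bL$-submodule $V\subseteq\bar N:=\bH\otimes_HN$, let $X(N,V)$ be the preimage of $V$ in $N$. It is Cohen--Macaulay. Let $N$ be the reflexive hull of $HX$, and $V$ be the $K$-span of the image of $X$. Since $\Lambda_\idp$ and $H_\idp$ have the same radical, $X$ and $X(N,V)$ agree in codimension one. So they are equal. Moreover, $V+\bH^-V=\bar N$.

The automorphism $(n,n')\mapsto(n+n',n-n')$ of $N\oplus N$ identifies $X\oplus X(N,\bH^-V)$ with $X(N\oplus N,V')$, where
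\[
V'=\bigl\{(v+w,v-w)\,\big|\,v\in V,\ w\in\bH^-V\bigr\}.
\]
This is an $\bH$-submodule of $\bar N\oplus\bar N^\sigma$ which projects onto both summands. So it is the fiber product of two surjections $\bar N\to Q$ and $\bar N^\sigma\to Q$. Let $F_1$ and $F_2$ be the images of $\Hom_H(M,N)$ in $Q^\flat$ and $(Q^\sigma)^\flat$. A surjection from a projective $\mathfrak S$-module is the sum of a projective cover and a zero map. Hence, $X(N\oplus N,V')$ is the sum of $X(Q,F_1,F_2)$ and an object of $\add M$. The claim follows from the Krull--Schmidt theorem. \qed

\smallskip
Every $\kO_{D_i}$-lattice lies in $\add(\kO_{D_i}\oplus\kO_{\widetilde D_i})$. So every $\mathfrak D$-lattice lies in $\add F$, where $F=\bigoplus_i\Ind(\kO_{D_i}\oplus\kO_{\widetilde D_i})$. The order $\End(\kO_{D_i}\oplus\kO_{\widetilde D_i})$ is nodal. For smooth $D_i$ it is a matrix ring, and for a node it consists of two hereditary orders with two simple modules each, glued along one of them. The order $\Gamma=\End(F)$ is a product of crossed products of these orders with the groups $G_i$. Crossed products of nodal orders with finite groups of invertible order are nodal \cite{BDcrossed}, so $\Gamma$ is nodal.

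A gluing datum is the same as a pair $F_1,F_2\in\add F$ with an isomorphism $\varphi:Q_1\to Q_2^\sigma$, where $Q_k^\flat=K\otimes_OF_k$. Let $Q_*^\flat=K\otimes_OF$. Let $L_j$ be the endomorphism fields of the simple $\bH$-modules, and $O_j\subset L_j$ be their valuation rings. In suitable bases,
\[
\End(Q_*)=\prod_jM_{m_j}(L_j),\quad\End(Q_*^\sigma)=\prod_jM_{m'_j}(L_j),\quad\Hom(Q_*,Q_*^\sigma)=\prod_jM_{m'_j\times m_j}(L_j).
\]
Each of the first two algebras is a rational envelope of $\Gamma$. By Harada's theorem \cite[Theorem 3.1]{BDreal}, we can choose the bases so that the hereditary cover of $\Gamma$ becomes $\prod_jH(O_j,\vec p_j)$ in the first and $\prod_jH(O_j,\vec p_j{}')$ in the second. Here $H(O_j,\vec p)$ is the order of matrices over $O_j$ which are block lower triangular modulo the maximal ideal, with block sizes $\vec p$.

Concatenating the block sizes, we get the hereditary order $\prod_jH\bigl(O_j,(\vec p_j,\vec p_j{}')\bigr)$. Its semi-simple quotient is the product of those of the two covers. Let $\Theta$ be the preimage in it of $\Gamma/\rad(\Gamma)\times\Gamma/\rad(\Gamma)$. By \cite[Theorem 2.12]{BDreal}, $\Theta$ is a nodal $\CC$-order. It has complementary idempotents $\varepsilon_1,\varepsilon_2$ with
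\[
\varepsilon_1\Theta\varepsilon_1=\Gamma,\qquad\varepsilon_2\Theta\varepsilon_2=\Gamma,\qquad\varepsilon_2\Theta\varepsilon_1=\prod_jM_{m'_j\times m_j}(O_j)\subseteq\rad(\Theta).
\]
Thus, a datum is a pair of projective right modules $P_k\in\add(\varepsilon_k\Theta)$, $k=1,2$, together with an isomorphism $\varphi:K\otimes_OP_1\to K\otimes_OP_2$.

\head{Claim 2} There are countably many tuples $(P_1,P_2,n,R,\psi)$, with $\Spec R$ a smooth affine curve and $\psi\in\Hom_\Theta(P_1,P_2)\otimes_OR\llbracket t\rrbracket$, such that every indecomposable datum is isomorphic to some $(P_1,P_2,t^{-n}\psi_b)$.

\head{Proof} Given an indecomposable datum, choose $n$ such that $t^n\varphi$ maps $P_1$ to $P_2$. This map is injective and lies in the radical, so it is a minimal projective presentation of its cokernel. Hence, the cokernel is an indecomposable $\Theta$-module of finite length, and together with $n$ it determines the datum.

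Since $\Theta$ is nodal, these modules lie in countably many one-parameter families \cite{DrozdNodal,BDnodal}. After deleting finitely many points from the base of such a family, its top is a sum of simple modules tensored with $R$, and so is the top of its first syzygy. So the family has a presentation $\psi$ with constant terms, which specializes to a minimal presentation in every fiber. The deleted points are taken care of by constant families. \qed

\smallskip
For a tuple from Claim 2, the maps $(t^{-n}\psi_b\alpha_1,-\alpha_2):N_1\oplus N_2\to Q_2^\sigma$ take values in a finitely generated $\Lambda$-submodule independent of $b$. They are the fibers of a homomorphism of finitely generated $\Lambda_R$-modules. For almost all $b$, their kernels are the fibers of its kernel. By Claim 1 and Lemma \ref{L:Summands}, $\Lambda$ is tame.
\end{proof}

\begin{theorem}\label{T:Main}
For a two-dimensional order $\Lambda$, the following statements are equivalent.
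\begin{enumerate}
\item[(a)] $\Lambda$ is tame.
\item[(b)] $\Lambda$ is not wild.
\item[(c)] $\Lambda$ is nodal in codimension one and its log center is log canonical.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma \ref{L:Exclusive} gives (a)$\Rightarrow$(b). Corollary \ref{C:N} and Theorem \ref{T:LC} give (b)$\Rightarrow$(c). Theorem \ref{T:Tame} gives (c)$\Rightarrow$(a).
\end{proof}

\begin{remark}
The orders of finite type \cite{Artin,RVdB,CHI} are the tame orders with klt log center. In that case there are no singular branches, and $S$ is regular in Proposition \ref{P:Structure}. Conversely, an order of finite type has no singular branches by Auslander's theorem \cite{Auslander}. If $S$ is simple elliptic or a cusp, Lemma \ref{L:Flat} gives infinitely many modules of the same rank.
\end{remark}

\begin{example}
Theorem \ref{T:Main} gives the following answers.
\begin{enumerate}
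\item[(i)] Let $A$ be an order over $\CC\llbracket x\rrbracket$ and $\Lambda=A\llbracket y\rrbracket$. Then $\Lambda$ is hereditary at all height one primes except possibly $(x)$, where it is nodal if and only if $A$ is. In that case $Z$ is regular and $\Delta$ has smooth support, so (LC) holds. Hence, \emph{$A$ is nodal if and only if $A\llbracket y\rrbracket$ is Cohen--Macaulay tame}.
\item[(ii)] Let $f,g\in\idm$ be such that $fg$ is reduced, and let $\zeta$ be a primitive $n$-th root of unity. Put
\[
\Lambda=T\langle u,v\rangle/(u^n-f,\ v^n-g,\ vu-\zeta uv).
\]
This order is hereditary in codimension one, with $Z=T$ and $\Delta=(1-\frac1n)\,\mathsf{div}(fg)$. So it is tame exactly when the log canonical threshold of $fg$ is at least $1-\frac1n$. For $f=y-x^2$ and $g=y+x^2$, it has finite type for $n\le3$, is tame of infinite type for $n=4$, and is wild for $n\ge5$.
\item[(iii)] For a linear form $l$, let $\Lambda_n(l)\subseteq M_n(T)$ consist of the matrices whose entries above the diagonal are divisible by $l$. Let $\Lambda_\infty(l)\subset M_2(T)$ consist of the matrices which are diagonal modulo $l$. For pairwise non-proportional forms $l_i$, the order $\Lambda_{n_1}(l_1)\otimes_T\dots\otimes_T\Lambda_{n_r}(l_r)$ satisfies (N), and $\Delta=\sum_i(1-\frac1{n_i})\,\mathsf{div}(l_i)$. It is tame if $\sum_i(1-\frac1{n_i})\le2$, and wild otherwise.
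\end{enumerate}
\end{example}

\end{document}
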